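\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Aut}{\operatorname{Aut}}
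\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Li}{\operatorname{Li}}
\setlist[enumerate]{label=\textup{(\roman*)}}

\title[Functional equations, theta functions and iterated integrals]
{Algebraic functional equations are solved by theta functions of iterated integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Web geometry, functional equations, addition theorems, iterated
integrals, theta functions, differential Galois theory}
\subjclass[2020]{Primary 53A60; Secondary 12H05, 14K25, 39B32}

\begin{document}

\begin{abstract}
We prove that a function satisfying an algebraic functional equation, linear
or not, with independent algebraic arguments is algebraic over iterated
integrals, their exponentials, and theta functions and their derivatives
evaluated at iterated integrals. The proof describes the extensions of a
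differential field on which its differential automorphisms act nilpotently.
\end{abstract}

\maketitle

\section{Introduction}

In 1823, Abel \cite{Abel} considered the problem of finding functions
$F_0,\ldots,F_k$ of one variable such that
\begin{equation}\label{eq:abel}
   P\bigl(x,y,F_0(u_0),\ldots,F_k(u_k)\bigr)=0,
\end{equation}
where $P$ and the arguments $u_j(x,y)$ are given. He eliminated the unknowns
one at a time and arrived at ordinary differential equations. These are in
general nonlinear, and the method does not tell what their solutions look
like.

When $P$ and the $u_j$ are algebraic, two families of examples are classical.
In the first, the arguments are linear and the equation is not. It contains
the addition formulas of the exponential and of the elliptic functions, and
Weierstrass's identity
\begin{equation}\label{eq:sigma}
   \sigma(x+y)\sigma(x-y)=\sigma(x)^2\sigma(y)^2\bigl(\wp(y)-\wp(x)\bigr).
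\end{equation}
In the second, the equation is linear and the arguments are not. It contains
Abel's theorem on abelian integrals, and the relation
\begin{equation}\label{eq:five}
   R(xy)=R(x)+R(y)-R\Bigl(\frac{x(1-y)}{1-xy}\Bigr)
   -R\Bigl(\frac{y(1-x)}{1-xy}\Bigr)
\end{equation}
for the Rogers dilogarithm.

The two families have been studied separately. Weierstrass proved that if
$F(x)$, $F(y)$ and $F(x+y)$ are algebraically dependent, then $F$ is an
algebraic function of $x$, of $e^{cx}$, or of an elliptic function; see
\cite{Villarino}, and \cite{Painleve} for several variables. Barsotti
characterized theta functions and their degenerations by equations with linear
arguments \cite{Barsotti,Bottacin}, and further equations of this kind are
solved in \cite{RochbergRubel,Bonk,BradenBuchstaber}. The second family
belongs to \emph{web geometry}: the level sets of the $u_j$ form a web, and
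identities like \eqref{eq:five} are its \emph{abelian relations}. Pereira and
Pirio asked which transcendental functions can occur in them, already for webs
defined by rational functions \cite[Section~6.2.1]{PereiraPirio}. Relations
given by iterated integrals are studied in \cite{Pirio}. Recently, Fazoli and
Pereira \cite{FazoliPereira} showed that the abelian relations of a
codimension-one web on a projective manifold are Liouvillian, as predicted in
\cite{MPP}.

This paper treats the general case. Neither the equation nor the arguments
need be linear, and the unknown functions may depend on any number of
variables.

\begin{definition}\label{def:addition}
Let $X$ be an irreducible complex variety. Two dominant rational maps
$u:X\dashrightarrow B$ and $v:X\dashrightarrow B'$ are \emph{independent} if
$(u,v):X\dashrightarrow B\times B'$ is dominant. A meromorphic germ $F$ on $B$
has an \emph{addition theorem} if there are $X$, $u$ and maps
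$v_1,\ldots,v_k$, each independent of $u$, such that $F\circ u$ is algebraic
over the field
\begin{equation}\label{eq:field}
   \C(X)\bigl(f\circ v_j \bigm| 1\leq j\leq k,\
   f\text{ a meromorphic germ}\bigr).
\end{equation}
\end{definition}

The germs $f$ are arbitrary, and the $v_j$ need not be independent of each
other. Equation \eqref{eq:abel}, with $P$ a polynomial and the $u_j$ pairwise
independent algebraic functions, is an addition theorem for $F_0$ as soon as
it does not hold for an arbitrary value of $F_0$. Here and below, statements
about germs are understood after moving the base point to a suitable nearby
point.

Let $K$ be a differential field of meromorphic germs. The \emph{iterated
integrals over $K$} of length $0$ are the germs algebraic over $K$. Those of
length at most $s+1$ are the linear combinations, with algebraic coefficients,
of germs whose first derivatives have length at most $s$. A \emph{theta
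function} is an entire function $\theta\neq0$ on $\C^g$ such that
$\theta(z+\lambda)/\theta(z)$ is the exponential of an affine function of $z$
for every $\lambda$ in the period lattice of an abelian variety. A
\emph{theta extension} of $K$ is a field generated over $K$ by finitely many
germs of the form
\begin{equation}\label{eq:generators}
   I,\qquad e^{I},\qquad \theta(I_1,\ldots,I_g),\qquad
   \frac{\partial\theta}{\partial z_a}(I_1,\ldots,I_g),
\end{equation}
where $I,I_1,\ldots,I_g$ are iterated integrals over $K$ and $\theta$ is a
theta function. Note that \eqref{eq:generators} is not iterated: exponentials
and theta functions are applied once, and nothing is integrated afterwards.

\begin{theorem}\label{thm:main}
Every germ on $B$ with an addition theorem is algebraic over a theta extension
of $\C(B)$. More generally, if $F_1\circ u,\ldots,F_r\circ u$ are
algebraically dependent over the field \eqref{eq:field}, then $F_1,\ldots,F_r$
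are algebraically dependent over a theta extension of $\C(B)$.
\end{theorem}

For linear equations, only iterated integrals remain.

\begin{theorem}\label{thm:linear}
If $F\circ u$ is a $\C(X)$-linear combination of germs $f\circ v_j$, with
$v_1,\ldots,v_k$ independent of $u$, then $F$ is an iterated integral over
$\C(B)$ of length at most $k-1$. In particular, let $u_0,\ldots,u_k$ be
pairwise independent rational maps and let $\sum_j u_j^*\eta_j=0$ be a
relation among germs of $p$-forms. Then the coefficients of the $\eta_j$ in
rational frames are iterated integrals of length at most $k-1$.
\end{theorem}

There is a converse, which shows that all the ingredients of
\eqref{eq:generators} occur, with integrals of every length. Call
\emph{hyperlogarithm} a germ
\begin{equation}\label{eq:hyperlog}
   \int_{0<t_1<\cdots<t_m<1}\frac{\dd t_1}{t_1-a_1}\cdots
   \frac{\dd t_m}{t_m-a_m},
\end{equation}
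where the $a_i$ are algebraic functions on $B$ with values outside $[0,1]$.
Let $\mathcal S$ be the ring generated by algebraic functions, primitives of
closed algebraic one-forms, and hyperlogarithms. It contains $\Li_m(a)$ for
every $m$ and every algebraic $a$, as one sees by integrating along a segment
from a nearby constant to $a$.

\begin{theorem}\label{thm:converse}
Every germ algebraic over a theta extension of $\C(B)$ built from iterated
integrals in $\mathcal S$ has an addition theorem.
\end{theorem}

We do not know whether $\mathcal S$ can be replaced by the ring of all
iterated integrals.

The method also applies to webs whose leaves are not algebraic, over an
arbitrary field of definition. One further extension is then needed. It is
\emph{strongly normal} in Kolchin's sense, that is, a differential Galois
extension whose group is algebraic but not necessarily linear.

\begin{theorem}\label{thm:webs}
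Let $K$ be a differential field of meromorphic germs on $\C^n$, finitely
generated over $\C$ as a differential field. Let $\F_0,\ldots,\F_k$ be
foliations of any codimensions defined over $K$, with $\F_0$ generically
transverse to each of the others. If a first integral of $\F_0$ is algebraic
over the differential field generated by $K$ and the first integrals of
$\F_1,\ldots,\F_k$, then it is algebraic over a theta extension of a strongly
normal extension of $K$.
\end{theorem}

Such a first integral need not be Liouvillian, even for a planar web defined
by rational one-forms (Remark~\ref{rmk:riccati}). For linear relations of
codimension-one webs with transcendental leaves on projective manifolds, the
theorem of \cite{FazoliPereira} gives information that
Theorem~\ref{thm:webs} does not.

\subsection*{Structure of the paper}
Section~\ref{sec:galois} sets up Galois theory in a universal differential
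field, and Section~\ref{sec:theta} constructs there the theta closure $T$ of a
base field. Section~\ref{sec:webs} shows that the differential automorphisms
of the universal field act on the solutions of a functional equation through a
\emph{nilpotent} group. As in \cite[Section~8]{FazoliPereira}, the point is
that two transverse fibrations have almost nothing in common. We combine this
with the commutator argument known for subdirect products of groups
\cite{BHMS}. Sections~\ref{sec:invariant} and~\ref{sec:nilpotent} are the core
of the paper. They prove a differential analogue of the Kronecker--Weber
theorem: every nilpotent extension lies in $T$ (Theorem~\ref{thm:nilpotent}).
Section~\ref{sec:converse} proves Theorem~\ref{thm:converse}, and
Section~\ref{sec:proofs} deduces the other three theorems.

\section{Galois theory in a universal differential field}\label{sec:galois}

Differential fields have characteristic zero and $n$ commuting derivations
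$\partial_1,\ldots,\partial_n$. Isomorphisms commute with the derivations, and
$L\langle a\rangle$ is the differential field generated by $a$ over $L$. We
refer to \cite{Kolchin,vdPS} for differential algebra.

\subsection{The universal field}
The theory of differentially closed fields is $\omega$-stable and eliminates
quantifiers and imaginaries \cite{McGrail}. We fix a saturated model $\U$ with
the cardinality of $\C$, and call \emph{small} the sets of smaller
cardinality. Let $L_0\subset\U$ be a small differential subfield. Then every
small extension of $L_0$ embeds in $\U$ over $L_0$, every embedding
$L_0\to\U$ extends to an automorphism of $\U$, and $L_0$ is the fixed field of
$\Aut(\U/L_0)$. The \emph{conjugates} of a tuple over a subfield $L$ are its
images under $\Aut(\U/L)$.

We identify the constants of $\U$ with $\C$. Given a differential field with
constants $\C$ which is countably generated over $\C$, we can choose the
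identification so that this field embeds $\C$-linearly in $\U$. Indeed, embed
a countable generating subfield, and extend the resulting map on its constants
to an isomorphism from $\C$ onto the constants of $\U$. The two maps combine,
because a differential field is linearly disjoint, over its own constants,
from the constants of any extension.

\begin{definition}
A differential subfield $L\subset\U$ is \emph{tame} if it is stable under
$\Aut(\U/L_0)$ for some small differential subfield $L_0\subset L$.
\end{definition}

The field $\C$ is tame. Tameness is preserved by finite composita, algebraic
closure, and adjunction of small sets. The next lemma is a form of stable
embeddedness; compare \cite[Appendix]{CH}.

\begin{lemma}\label{lem:tame}
Let $L$ be tame.
\begin{enumerate}
\item For every finite tuple $a$ and every sufficiently large small
$L_1\subset L$, the conjugates of $a$ over $L_1$ are its conjugates over $L$.
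\item Every isomorphism from $L$ onto a tame field extends to an automorphism
of $\U$.
\item The fixed field of $\Aut(\U/L)$ is $L$.
\item Suppose that the differential fields $L$ and $L'$ contain a small field
$L_0$ and are stable under $\Aut(\U/L_0)$. Then they are linearly disjoint
over $L\cap L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Ritt--Raudenbush theorem, the ideal of differential equations of $a$
over $L$ is finitely generated as a radical differential ideal. Let
$L_1\supset L_0$ contain the coefficients of the generators. Then
$\Aut(\U/L_1)$ preserves $L$ and this ideal. Hence all conjugates of $a$ over
$L_1$ satisfy the same equations over $L$.

Let $\varphi$ be an isomorphism as in (ii), and let $\tau\in\Aut(\U)$ extend
$\varphi|_{L_1}$. For a finite tuple $e$ in $L$, choose
$\sigma\in\Aut(\U/L_1)$ with $\sigma e=\tau^{-1}\varphi e$. The tuples
$(a,e)$, $(\sigma^{-1}a,e)$ and
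$\tau\sigma(\sigma^{-1}a,e)=(\tau a,\varphi e)$ satisfy the same equations
over $\Q$. Thus $a\mapsto\tau a$ extends $\varphi$ to $L\langle a\rangle$. A
transfinite back-and-forth argument now gives (ii), since at each stage only a
small set has been adjoined. Assertion (i) follows from (ii) and the first
paragraph, and (iii) follows from (i).

For (iv), let $\sum b_ia_i=0$ be the unique relation with $b_i\in L'$ and
$b_1=1$ for a minimal $L'$-linearly dependent family $(a_i)$ in $L$. The group
$\Aut(\U/L)$ preserves $L'$, so it fixes the $b_i$. By (iii), they lie in $L$.
\end{proof}

\subsection{Strongly normal extensions}
Let $L\supset\C$ be a differential subfield of $\U$. A finitely generated
differential extension $L'/L$ in $\U$ is \emph{strongly normal} if, for every
$L$-embedding $\sigma$ of $L'$ in a differential overfield, $L'\sigma(L')$ is
generated by $L'$ and constants. Its automorphisms form a complex algebraic
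group, and the Galois correspondence holds \cite[Chapter~VI]{Kolchin}. If $L$
is algebraically closed, the group is connected. Since small extensions embed
in $\U$, the definition gives the following criterion.

\begin{lemma}\label{lem:criterion}
Let $L_0\subset L$ be small and let $e$ be a finite tuple whose conjugates
over $L_0$ all lie in $\C L_0\langle e\rangle$. Then $L\langle e\rangle/L$ is
strongly normal.
\end{lemma}

We need one result from stability theory. A stationary type which is not
orthogonal to the constants has a nonalgebraic definable image internal to the
constants, and an internal type has a fundamental system of solutions
\cite[Chapter~7, \S4]{Pillay}. In algebraic terms, this reads as follows.
Conjugates are \emph{independent} if they generate linearly disjoint
differential fields.

\begin{theorem}\label{thm:internal}
Let $L_0$ be a small algebraically closed differential subfield and let
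$f\in\U$. Suppose that the differential field generated over $L_0$ by finitely
many independent conjugates of $f$ contains a constant outside $L_0$. Then
there are $e\in L_0\langle f\rangle\setminus L_0$ and conjugates
$e_1,\ldots,e_r$ of $e$ over $L_0$ such that every conjugate of $e$ over $L_0$
lies in $\C L_0\langle e_1,\ldots,e_r\rangle$.
\end{theorem}

For $R\subset\U$, let $\Omega(R)$ be the set of one-forms $\sum r_i\dd x_i$
with $r_i\in R$, and put $\dd f=\sum\partial_if\,\dd x_i$. Let $G$ be a
connected commutative complex algebraic group, written additively. We denote
by $Z_G(R)$ the set of closed $\Lie G$-valued one-forms with coefficients in
$R$. Pulling back the Maurer--Cartan form defines a surjective homomorphism
\[
   \dlog:G(\U)\longrightarrow Z_G(\U)
\]
with kernel $G(\C)$. If $\dlog\gamma\in Z_G(L)$, then $L(\gamma)/L$ is
strongly normal, and $\sigma\mapsto\sigma\gamma-\gamma$ embeds its group in
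$G$. Conversely, if $L$ is algebraically closed, every strongly normal
extension of $L$ with group $G$ has this form \cite[Chapter~VI]{Kolchin}.

\begin{definition}
A \emph{principal extension} $L(\Gamma)$ of $L$ is either a field $L(\gamma)$,
where $\Gamma$ is connected and commutative, $\gamma\in\Gamma(\U)$ is generic
over $L$ and $\dlog\gamma\in Z_\Gamma(L)$, or a Picard--Vessiot extension with
unipotent group $\Gamma$.
\end{definition}

In both cases $L(\Gamma)$ is the function field of $\Gamma_L$, the Galois
group $\Gamma(\C)$ acts by translations, and the derivations preserve the
structure sheaf.

\begin{lemma}\label{lem:simple}
No ideal sheaf on $\Gamma_L$ other than $0$ and $\OO$ is stable under the
derivations.
\end{lemma}

\begin{proof}
For Picard--Vessiot extensions, this is the simplicity of the Picard--Vessiot
ring. In the commutative case, the irreducible components of the zero set of a
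stable ideal are stable. The generic point of such a component solves
$\dlog\gamma'=\dlog\gamma$ in an extension of $L$. As $\U$ is differentially
closed, the component contains a solution $\gamma'\in\Gamma(\U)$. But
$\gamma'\in\gamma+\Gamma(\C)$ is generic in $\Gamma_L$.
\end{proof}

\section{The theta closure}\label{sec:theta}

A \emph{base field} is the algebraic closure $E\subset\U$ of a differential
field countably generated over $\C$. We fix one, and put $\GG=\Aut(\U/E)$.

\subsection{Iterated integrals and abelian functions}
Put $\I_0=E$, let $\I_{s+1}$ be the $E$-span of the elements $f\in\U$ with
$\dd f\in\Omega(\I_s)$, and let $\I=\bigcup_s\I_s$. By the Leibniz rule, $\I$
is a differential ring. A finite subset of $\I$ lies in a differential
$E$-module which is a successive extension of trivial ones. Hence $\I$ is the
directed union of the Picard--Vessiot rings $E[N]$ with unipotent group $N$.
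Its fraction field $T_1$ is therefore a union of purely transcendental
extensions of $E$. In particular,
\begin{equation}\label{eq:points}
   A(T_1)=A(E)\qquad\text{for every abelian variety }A.
\end{equation}

For a complex abelian variety $A$, possibly zero, let $A^\natural\to A$ be its
universal extension by a vector group. It is functorial in $A$, and
\begin{equation}\label{eq:cohomology}
   H^0(A^\natural,\OO)=\C,\qquad H^1(A^\natural,\OO)=0;
\end{equation}
see \cite{Laumon,Brion}. A point $p\in A^\natural(\U)$ is \emph{admissible} if
$\dlog p$ has coefficients in $\I$. Admissible points form a group containing
$A^\natural(E)$. Let $T_2$ be the field generated over $T_1$ by all admissible
points, for all $A$.

\begin{lemma}\label{lem:generic}
Every admissible point can be written as $p=p_0+\iota(p')$, where
$p_0\in A^\natural(\I)$, $\iota:A'^\natural\to A^\natural$ is a homomorphism,
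and $p'\in A'^\natural(\U)$ is admissible and generic over $T_1$.
\end{lemma}

\begin{proof}
Let $A'\subset A$ be a minimal abelian subvariety such that $p$ maps to an
$E$-point of $A/A'$, and let $A''$ be a complement of $A'$ up to isogeny. Lift
$p$ to $(p',p'')$ under the isogeny
$A'^\natural\times A''^\natural\to A^\natural$. Both components are
admissible. The point $p''$ maps to $A''(E)$, so it is the sum of an $E$-point
and an admissible point of the vector subgroup. The latter has coordinates in
$\I$. Thus $p''\in A''^\natural(\I)$.

Let $\Gamma\subset A'^\natural$ be the Galois group of $T_1(p')/T_1$. The
image of $p'$ in $A'^\natural/\Gamma$ is a $T_1$-point. By \eqref{eq:points}
and the minimality of $A'$, the group $\Gamma$ surjects onto $A'$. Then
$A'^\natural/\Gamma$ is a vector group, and it is zero by
\eqref{eq:cohomology}. Hence $p'$ is generic.
\end{proof}

A \emph{model} is a variety $Y=N_E\times A^\natural_E$ given by a ring
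$E[N]\subset\I$ as above and a point $p\in A^\natural(\U)$, generic over
$T_1$, such that $\dlog p$ has coefficients in $E[N]$. Its function field is
$E(Y)=E(N)(p)\subset T_2$. The derivations preserve $\OO_Y$. They preserve no
prime divisor of $Y$, by Lemma~\ref{lem:simple} applied to $E(N)/E$ and to
$E(Y)/E(N)$.

\begin{corollary}\label{cor:models}
Suppose given a model $Y$, finitely many elements of $T_2$, finitely many
elements of $\I$, and finitely many admissible points. There is a model $Y'$
on which these become, respectively, rational functions, regular functions and
morphisms, and such that $E(Y)\subset E(Y')$ is induced by a surjective
morphism $Y'\to Y$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:generic} to the tuple of all admissible points involved,
including the point $p$ of $Y$, and take $E[N']\supset E[N]$ large enough. In
$p=p_0+\iota(p')$, the homomorphism $\iota$ is surjective because $p$ is
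generic over $T_1$. The morphism $N'_E\to N_E$ is also surjective.
\end{proof}

\subsection{Theta elements}
A \emph{connection form} is a rational one-form $\eta$ on $A^\natural$ which,
locally for the Zariski topology, is the sum of $\dd h/h$, with $h$ rational,
and a regular form. The functions $h$ define a divisor $\dv\eta$.

\begin{definition}
An element $\vartheta\in\U^*$ is a \emph{theta element} if
\begin{equation}\label{eq:theta-element}
   \dlog\vartheta-p^*\eta\in\Omega(\I)
\end{equation}
for some connection form $\eta$ and some admissible point $p$ outside
$\dv\eta$. The \emph{theta closure} $T$ of $E$ is the algebraic closure of the
field generated over $T_2$ by all theta elements.
\end{definition}

Theta elements form a group, as one sees by taking products of abelian
varieties. The definitions of $T_1$, $T_2$ and $T$ are algebraic, so these
differential fields are stable under every automorphism of $\U$ which
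preserves $E$. In particular, they are tame and $\GG$-stable.

\begin{lemma}\label{lem:existence}
Every divisor on $A^\natural$ is the divisor of a connection form $\eta$. For
every such $\eta$ and every admissible $p$ outside $\dv\eta$, there is a
$\vartheta$ satisfying \eqref{eq:theta-element}.
\end{lemma}

\begin{proof}
The cotangent bundle of $A^\natural$ is trivial, so
$H^1(A^\natural,\Omega^1)=0$. This gives the first assertion. The form
$\dd\eta$ is regular, hence invariant by \eqref{eq:cohomology}. Invariant
one-forms pull back under $p$ to differentials of elements of $\I$. Therefore
$\dd(p^*\eta)=\sum c_{ab}\,\dd J_a\wedge\dd J_b$ with $c_{ab}\in\C$ and
$J_a\in\I$. The form $p^*\eta-\sum c_{ab}J_a\,\dd J_b$ is closed, so it equals
$\dlog\vartheta$ for some $\vartheta$.
\end{proof}

\begin{lemma}\label{lem:analytic}
Let $K$ be a differential field of meromorphic germs. Define admissible points
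and theta elements as above, using germs and the iterated integrals over $K$.
Then the coordinates of an admissible point, and every theta element, lie in a
theta extension of $K$.
\end{lemma}

\begin{proof}
Write $A=\C^g/\Lambda$ and $A^\natural=(\Lambda\otimes\C)/\Lambda$, and let
$z:\Lambda\otimes\C\to\C^g$ be the projection. An admissible point $p$ is the
class of a vector $J$ of iterated integrals. Let $\theta$ be a theta function
whose divisor is ample and does not contain the image of $p$. There are linear
forms $\lambda_a$ on $\Lambda\otimes\C$ such that the functions
$\zeta_a=\partial\log\theta/\partial z_a-\lambda_a$ are $\Lambda$-periodic. It
is classical that the $\zeta_a$ are rational on $A^\natural$, and that
together with quotients $\tilde\theta/\theta^m$ of theta functions they
generate the ring of the affine open set $\{\theta\neq0\}$; see \cite{FW}.
This proves the first assertion.

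The form $\sum\zeta_a\dd z_a$ is a connection form with the same divisor as
$\theta$. Since $\Pic A^\natural=\Pic A$, any connection form satisfies
$\dv\eta=\dv(h\theta_1/\theta_2)$, with $h$ rational and $\theta_1,\theta_2$
chosen like $\theta$. Regular one-forms on $A^\natural$ are invariant, so
$\eta-\dlog(h\theta_1/\theta_2)$ has affine coefficients on
$\Lambda\otimes\C$. Thus \eqref{eq:theta-element} gives
$\vartheta=h(p)\,\theta_1(zJ)\,\theta_2(zJ)^{-1}e^I$ for an iterated integral
$I$.
\end{proof}

\section{From functional equations to nilpotent groups}\label{sec:webs}

Let $K=\C K_0\subset\U$, with $K_0$ a countable differential field. A
\emph{foliation} $\F_j$ over $K$ is a subspace $N_j^*\subset\Omega(K)$ such
that $\U N_j^*$ has a basis of exact forms
$\dd t_{j,1},\ldots,\dd t_{j,q_j}$. We fix foliations $\F_0,\ldots,\F_k$ with
\[
   N_0^*\cap N_j^*=0\qquad(1\leq j\leq k),
\]
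and enlarge $K_0$ so that they are defined over $K_0$. Put
\[
   \U_j=\{f\in\U\mid\dd f\in\U N_j^*\},\qquad L_j=K\langle\U_j\rangle .
\]
These fields are stable under $\Aut(\U/K_0)$. If $f\in\U_j$, then
\begin{equation}\label{eq:chain}
   \dd f=\sum_a f_a\,\dd t_{j,a}\qquad\text{with }f_a\in\U_j,
\end{equation}
because $\sum\dd f_a\wedge\dd t_{j,a}=0$.

\subsection{Two transverse foliations}

\begin{lemma}\label{lem:disjoint}
For $j\geq1$, the fields $\U_0$ and $\U_j$ are linearly disjoint over $\C$.
\end{lemma}

\begin{proof}
Otherwise, take a shortest relation $\sum a_ib_i=0$ with $a_i\in\U_0$,
$a_1=1$, and $b_i\in\U_j$ linearly independent over $\C$. The opposite forms
$\sum b_i\dd a_i$ and $\sum a_i\dd b_i$ lie in $\U N_0^*$ and $\U N_j^*$, so
both vanish. By \eqref{eq:chain} and minimality, $\dd a_i=0$ for all $i$. This
contradicts the independence of the $b_i$.
\end{proof}

\begin{proposition}\label{prop:pairs}
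The compositum of the fields $L_0\cap L_j$, $1\leq j\leq k$, is the union of
an increasing sequence of strongly normal extensions of $K$. If $K=\C(X)$ and
the $t_{j,a}$ can be chosen in $K$, this compositum is algebraic over $K$.
\end{proposition}

\begin{proof}
Enumerate $K_0$. Let $L_j^m$ be the field generated by the first $m$ elements
of $K_0$ and the derivatives of order at most $m$ of the elements of $\U_j$.
It is stable under $\Aut(\U/K_0)$, and $L_j=\bigcup_mL_j^m$. By
\eqref{eq:chain}, $L_j^m=\U_j(s_j)$ for a finite tuple $s_j$.

Fix $j\geq1$ and put $s=(s_0,s_j)$. Choose subfields $R_0\subset\U_0$ and
$R_j\subset\U_j$, finitely generated over $\C$, such that the ideal of
algebraic relations of $s$ over $\U_0\U_j$ is defined over $R=R_0R_j$. By
Lemma~\ref{lem:disjoint}, the three fields $\U_0R$, $\U_jR$ and $R(s)$ are
linearly disjoint over $R$. Hence $L_0^m\cap L_j^m\subset R(s)$, and this
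intersection is finitely generated over $\C$. The compositum of these
intersections over $j$ is therefore a field $\C(e)$, with $e$ finite, stable
under $\Aut(\U/K_0)$. By Lemma~\ref{lem:criterion}, $K\langle e\rangle/K$ is
strongly normal. Letting $m$ grow proves the first assertion.

For the second, complete $(t_0,t_j)$ to a transcendence basis $(t_0,t_j,w)$ of
$K$, and let $\U'_j\supset\U_j$ be the field of first integrals of the
foliation defined by $(t_j,w)$. Then $L_0=K\U_0$ is algebraic over
$\U_0(t_j,w)$, and $L_j=K\U_j$ is algebraic over $\U_j'(t_0)$. By
Lemma~\ref{lem:disjoint}, these two fields are linearly disjoint over
$\C(t_0,t_j,w)$. Their algebraic closures therefore meet in $\overline K$.
\end{proof}

\subsection{Commutators}
Let $E$ be the algebraic closure of the compositum in
Proposition~\ref{prop:pairs}. It is a base field. Put $\GG=\Aut(\U/E)$ and
\[
   M_0=L_0\cap(L_1\cdots L_k).
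\]

\begin{proposition}\label{prop:commutator}
The group $\GG$ acts on $M_0$ through a nilpotent group of class at most
$k-1$. Moreover, if $F\in L_0\cap(L_1+\cdots+L_k)$, then
\[
   (\sigma_1-1)\cdots(\sigma_k-1)F=0
   \qquad\text{for all }\sigma_1,\ldots,\sigma_k\in\GG.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tame}(iv), $L_0$ and $L_j$ are linearly disjoint over their
intersection, which $\sigma_j$ fixes. So $L_0L_j$ has an automorphism equal to
$\sigma_j$ on $L_0$ and to the identity on $L_j$. By Lemma~\ref{lem:tame}(ii),
it extends to some $\tau_j\in\Aut(\U/K)$.

Every $\tau_j$ preserves every $L_i$. Hence the iterated commutator of
$\tau_1,\ldots,\tau_k$ is the identity on each of $L_1,\ldots,L_k$, and thus
on $M_0$. On $M_0\subset L_0$ it agrees with the commutator of the $\sigma_j$.
In the same way, $(\tau_1-1)\cdots(\tau_k-1)$ annihilates each of
$L_1,\ldots,L_k$, and agrees on $L_0$ with $(\sigma_1-1)\cdots(\sigma_k-1)$.
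\end{proof}

\section{Invariant forms over the theta closure}\label{sec:invariant}

In this section, $E$ is any base field, and $G$ is $\Ga$, $\Gm$ or an abelian
variety. For a differential field $L$, we write $Z(L)=Z_G(L)$, and we let
$Z_0(L)\subset Z(L)$ be the $\Q$-span of $\dlog G(L)$. Since $G(T)$ is
divisible, $Z_0(T)=\dlog G(T)$. The following result says that $T$ has no
central extension with group $G$.

\begin{theorem}\label{thm:invariant}
The group $\GG$ fixes no nonzero element of $Z(T)/Z_0(T)$.
\end{theorem}

The proof descends through the fields $T\supset T_2\supset T_1$. At each step,
the singularities of an invariant class form a finite set of divisors stable
under all translations of a group, so there are none.

\subsection{Removable singularities}
A \emph{movable place} of a differential field $L$ is a discrete valuation
ring $\OO\supset\C$ with fraction field $L$ which is stable under the
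derivations, while its maximal ideal is not. If $h$ is a uniformizer, some
$\partial=\partial_i$ makes $\partial h$ a unit, and then $\partial$ raises
the order of every pole by exactly one. The prime divisors of principal
extensions and of models give movable places. A form $\beta\in Z(L)$ is
\emph{regular} at $\OO$ if its coefficients lie in $\OO$. It is
\emph{removable} at $\OO$ if it differs from a regular form by an element of
$Z_0(L)$.

\begin{lemma}\label{lem:local}
Let $\OO$ be a movable place of $L$ with uniformizer $h$, and let
$\beta\in Z(L)$.
\begin{enumerate}
\item If $G$ is an abelian variety, $\beta$ is removable if and only if it is
regular.
\item If $G=\Gm$, then $\beta$ is removable if and only if
$\beta-q\,\dd h/h$ is regular for some $q\in\Q$.
\item If $\beta$ is removable at a movable place $\OO'$ of an extension of $L$
which dominates $\OO$, then it is removable at $\OO$.
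\end{enumerate}
\end{lemma}

\begin{proof}
Points of $G(\OO)$ have regular logarithmic differentials. This gives (i),
since $G(L)=G(\OO)$ by properness, and (ii), since
$L^*=h^{\mathbb Z}\OO^*$. In (iii), $h$ is a uniformizer of $\OO'$, because
$\partial h$ is a unit. So only the case $G=\Ga$ remains. Subtracting an exact
form over $L$, we may assume that $\beta(\partial)$ has at most a simple pole.
If $\beta-\dd f$ is regular at $\OO'$, then $\partial f$ has at most a simple
pole. Hence $f\in\OO'$, and $\beta$ is regular.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $L'=L(\Gamma)$ be a principal extension, where $\Gamma$ is a torus, a
unipotent group, or of the form $A^\natural$. Let $\beta\in Z(L')$. Suppose
that $\sigma\beta-\beta$ is removable along every prime divisor of $\Gamma_L$,
for every $\sigma\in\Gamma(\C)$. Then so is $\beta$. Moreover, unless $G=\Gm$
and $\Gamma=A^\natural$, the form $\beta$ is congruent modulo $Z_0(L')$ to a
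form with coefficients in $H^0(\Gamma_L,\OO)$.
\end{lemma}

\begin{proof}
The prime divisors along which $\beta$ is not removable are among its poles.
They form a finite set, stable under the Zariski dense group $\Gamma(\C)$.
This set is therefore empty.

If $G$ is an abelian variety, $\beta$ is now regular. If $G=\Gm$, the numbers
$q$ of Lemma~\ref{lem:local}(ii) define a $\Q$-divisor. It has a principal
multiple when $\Gamma$ is a torus or is unipotent, and the claim follows.

Let $G=\Ga$. For each prime divisor $D$, choose $f_D\in L'$ such that
$\beta-\dd f_D$ is regular along $D$, with $f_D=0$ for almost all $D$. For an
affine open set $V$, let $\mathcal J(V)$ consist of the $a\in\OO(V)$ for which
some $r\in L'$ satisfies $af_D-r\in\OO_D$ for all $D$ meeting $V$. This ideal
is nonzero and compatible with localization. It is stable under each
derivation $\partial$, because
\[
   \partial(a)f_D-\bigl(\partial r-a\beta(\partial)\bigr)
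   =\partial(af_D-r)+a\bigl(\beta(\partial)-\partial f_D\bigr)\in\OO_D .
\]
By Lemma~\ref{lem:simple}, $\mathcal J=\OO$. So on each $V$ there is a
rational function $r_V$ with the polar parts of the $f_D$. The differences
$r_V-r_{V'}$ are regular, and $H^1(\Gamma_L,\OO)=0$. Hence a single $f\in L'$
has all these polar parts, and $\beta-\dd f$ is regular.
\end{proof}

\subsection{Forms which are integrable in the theta closure}

\begin{lemma}\label{lem:kernel}
Let $L=T_2(\vartheta_1,\ldots,\vartheta_r)$, where $r\geq0$ and the
$\vartheta_i$ are theta elements algebraically independent over $T_2$. Every
$\beta\in Z(L)\cap Z_0(T)$ has a positive integer multiple of the form
$\dlog\psi+\dlog\vartheta$, where $\psi\in G(L)$ and $\vartheta$ is a theta
element. The second term is absent unless $G=\Gm$.
\end{lemma}

\begin{proof}
Write $\beta=\dlog\psi$, with $\psi$ algebraic over
$L'=L(\vartheta_{r+1},\ldots,\vartheta_s)$ and all the $\vartheta_i$
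algebraically independent over $T_2$. Replace $\psi$ by the sum of its
algebraic conjugates, and $\beta$ by the corresponding multiple. Then
$\psi\in G(L')$. The extension $L'/L$ is principal with group $\Gm^{s-r}$, and
$\chi(\sigma)=\sigma\psi-\psi$ defines a homomorphism of algebraic groups
$\chi:\Gm^{s-r}\to G$. The point
$\psi-\chi(\vartheta_{r+1},\ldots,\vartheta_s)$ is invariant, so it lies in
$G(L)$. Finally, $\chi$ is a monomial if $G=\Gm$, and is trivial otherwise.
\end{proof}

\begin{lemma}\label{lem:removable}
Let $Y$ be a model. Every $\beta\in Z(E(Y))\cap Z_0(T)$ is removable along
every prime divisor of $Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kernel} with $r=0$, a multiple of $\beta$ is
$\dlog\psi+p^*\eta+\alpha$, with $\psi\in G(T_2)$ and $\alpha\in\Omega(\I)$.
The last two terms occur only for $G=\Gm$. By Corollary~\ref{cor:models},
there is a model $Y'$ surjecting onto $Y$ on which $\psi$ is rational,
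$\alpha$ is regular, and $p$ is a morphism to $A^\natural$. Every prime
divisor of $Y$ is dominated by a prime divisor $D'$ of $Y'$. Near the image
under $p$ of the generic point of $D'$, the form $\eta$ is $\dd h/h$ plus a
regular form. Hence $p^*\eta-\dlog h(p)$ is regular along $D'$, and $\beta$ is
removable along $D'$. We conclude by Lemma~\ref{lem:local}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Let $\beta\in Z(T)$ represent an invariant class. The quotient $Z(T)/Z_0(T)$
is a $\Q$-vector space. So we may replace $\beta$ by a nonzero rational
multiple, or by an average of finitely many of its conjugates. All fields
below are tame, so their automorphisms over $E$ extend to elements of $\GG$.

\emph{Descent to $T_2$.} The form $\beta$ is defined over a finite Galois
extension of a field $L$ as in Lemma~\ref{lem:kernel}. After averaging,
$\beta\in Z(L)$. The extension $L/T_2$ is principal with group
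$\Gamma=\Gm^r$. For $\sigma\in\Gamma(\C)$, we have
$\sigma\beta-\beta\in Z(L)\cap Z_0(T)$. By Lemma~\ref{lem:kernel}, this form
lies in $Z_0(L)+Z(T_2)$, so it is removable everywhere on $\Gamma_{T_2}$. By
Lemma~\ref{lem:descent}, we may assume that the coefficients of $\beta$ are
Laurent polynomials in the $\vartheta_i$. Averaging over the $m$-torsion of
$\Gamma$, for large $m$, leaves only the constant terms. Thus we may assume
that $\beta\in Z(T_2)$.

\emph{Descent to $T_1$.} Choose a model $Y=N_E\times A^\natural_E$, with point
$p$, such that $\beta\in Z(E(Y))$, and put $E'=E(N)$. By
Lemma~\ref{lem:removable}, the hypothesis of Lemma~\ref{lem:descent} holds for
the principal extension $E(Y)/E'$. If $G\neq\Gm$, then \eqref{eq:cohomology}
shows that $\beta$ is congruent to a form over $E'$.

Let $G=\Gm$. After multiplication by an integer, the numbers $q$ of
Lemma~\ref{lem:local}(ii) define a divisor $D$ on $A^\natural_{E'}$. Since
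$A^\natural\to A$ is an affine bundle and $E'/E$ is purely transcendental,
$\Pic A^\natural_{E'}=\Pic A_E$. The N\'eron--Severi groups of $A_E$ and $A$
coincide. Every class in $\Pic^0A_E$ is the difference between a translate of
a fixed ample divisor on $A$ and that divisor. Therefore
\[
   D=\dv h+D_0+t_a^*D_1,
\]
where $h\in E(Y)^*$, the divisors $D_0,D_1$ are defined over $\C$, and $t_a$
is the translation by a point $a\in A^\natural(E)$. By
Lemma~\ref{lem:existence}, there are connection forms $\eta_0,\eta_1$ with
divisors $D_0,D_1$, and theta elements $\vartheta_0,\vartheta_1$ attached to
$(p,\eta_0)$ and $(p+a,\eta_1)$. The form
\[
   \beta-\dlog h-p^*\eta_0-(p+a)^*\eta_1
\]
has no poles on $A^\natural_{E'}$, so its coefficients lie in $E'$. Hence
$\beta-\dlog(h\vartheta_0\vartheta_1)$ lies in $Z(T_1)$. In all cases, we may
assume that $\beta\in Z(T_1)$.

\emph{Descent to $\I$.} Now $\beta\in Z(E(N))$ for some unipotent $N$.
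Lemma~\ref{lem:removable}, with $A=0$, and Lemma~\ref{lem:descent} allow us to
assume that $\beta$ has coefficients in $E[N]\subset\I$. If $G=\Ga$, its
primitives lie in $\I$. If $G=\Gm$, the solutions of $\dlog\vartheta=\beta$
are theta elements. If $G$ is an abelian variety, lift $\beta$ by a linear
section of $\Lie G^\natural\to\Lie G$; the lift is the logarithmic
differential of an admissible point. In each case, $\beta\in Z_0(T)$.
\end{proof}

\section{Nilpotent extensions}\label{sec:nilpotent}

\begin{theorem}\label{thm:nilpotent}
Let $E$ be a base field, and let $M\supset E$ be a differential subfield of
$\U$ stable under $\GG=\Aut(\U/E)$. If $\GG$ acts on $M$ through a nilpotent
group, then $M$ is contained in the theta closure $T$ of $E$.
\end{theorem}

We do not assume that the elements of $M$ satisfy any differential equation.

\begin{lemma}\label{lem:primitive}
Under the hypotheses of Theorem~\ref{thm:nilpotent}, suppose that
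$M\not\subset T$. Then there are a group $G$, equal to $\Ga$, $\Gm$ or an
abelian variety, and a point $\phi\in G(MT)\setminus G(T)$ with
$\dlog\phi\in Z_G(T)$.
\end{lemma}

\begin{proof}
Let $f\in M\setminus T$. By Lemma~\ref{lem:tame}(i), there is a small
algebraically closed differential field $E_0\subset T$ such that
$E\subset\overline{\C E_0}$ and all conjugates of $f$ over $E_0$ are
conjugates over $T$. In particular, they lie in $M$.

Let $f_1,f_2,f_3$ be independent conjugates of $f$ over $E_0$, and put
$L=E_0\langle f_1,f_2,f_3\rangle$. The symmetric group $S_3$ acts on $L$ over
$E_0$ by permuting them. Suppose that all constants of $L$ lie in $E_0$. Then
$L$ is linearly disjoint over $E_0$ from $\C E_0$. As $E_0$ is algebraically
closed, it is also linearly disjoint from $\overline{\C E_0}$. By
Lemma~\ref{lem:tame}(ii), every permutation of the $f_i$ then extends to an
element of $\GG$. This makes $S_3$ a subquotient of a nilpotent group, which
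is impossible.

So Theorem~\ref{thm:internal} applies and gives $e,e_1,\ldots,e_r$. The $e_i$
lie in $MT$. The conjugates of $e\in E_0\langle f\rangle$ over $E_0$ are
conjugates over $T$, and there is more than one, so $e\notin T$. By
Lemma~\ref{lem:criterion}, $T'=T\langle e_1,\ldots,e_r\rangle\subset MT$ is a
nontrivial strongly normal extension of $T$. Its Galois group is connected. By
Lemma~\ref{lem:tame}(ii), it is a quotient of the image of $\Aut(\U/T)$ in
$\Aut(M)$, so it is nilpotent. It therefore has a nontrivial commutative
quotient, and hence a nontrivial quotient $G$ of one of the three stated
types. The corresponding subfield of $T'$ is $T(\phi)$, with $\phi$ as
required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nilpotent}]
Suppose that $M\not\subset T$, and take $G$ as in Lemma~\ref{lem:primitive}.
The $\GG$-module
\[
   Q=\{\phi\in G(MT)\mid\dlog\phi\in Z_G(T)\}/G(T)
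\]
is nonzero, and $\dlog$ embeds it in $Z(T)/Z_0(T)$. By
Theorem~\ref{thm:invariant}, it has no nonzero invariant element.

Let $\HH$ be the image of $\Aut(\U/T)$ in $\Aut(M)$. It is a normal subgroup
of the image of $\GG$. Send $\phi$ to the homomorphism
$\chi_\phi(\rho)=\rho\phi-\phi$. By Lemma~\ref{lem:tame}(iii), this embeds $Q$
in $\Hom(\HH,G(\C))$. For $\sigma\in\GG$, we have
\[
   \chi_{\sigma\phi-\phi}(\rho)=\chi_\phi(\sigma^{-1}\rho\sigma\rho^{-1}).
\]
If $\GG$ acts on $M$ with nilpotency class $c$, it follows that every product
of $c$ operators $\sigma-1$ annihilates $Q$. Take a longest product which does
not annihilate $Q$, possibly the empty one. Its image consists of invariant
elements, a contradiction.
\end{proof}

\section{Addition theorems for hyperlogarithms and theta functions}
\label{sec:converse}

In this section we prove Theorem~\ref{thm:converse}. Call a holomorphic
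function $F$ on a ball in $B$ \emph{additive} if, over every general point of
the ball, there is an identity of holomorphic germs
$F\circ u=\sum_jf_j\circ v_j$ at a point of a smooth variety $X$ where all the
maps $(u,v_j)$ are submersions.

Given two such identities, on $X$ and $X'$, the maps $(u,v_j,v'_l)$ are
submersions on $X\times_BX'$. Hence additive functions form a ring. The same
construction combines finitely many addition theorems over a common point. So
Theorem~\ref{thm:converse} follows from the two propositions below.

\begin{proposition}\label{prop:additive}
Every element of $\mathcal S$ is additive.
\end{proposition}

\begin{proof}
We may replace $B$ by an \'etale cover of an open subset. For a rational
function $a$, write $a=(a+y)-y$ on $B\times\C$. A closed rational one-form is
the pullback of an invariant form under a rational map $\phi$ to a commutative
algebraic group $G$ \cite{FW}. Its primitive is $\lambda(\phi+y)-\lambda(y)$
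on $B\times G$, where $\lambda$ denotes local primitives of the invariant
form.

For hyperlogarithms, we use the two additivity properties of Aomoto's
integrals \cite{Aomoto,BGSV}. Let $\ell=(\ell_0,\ldots,\ell_m)$ be linear
forms on $V=\C^{m+1}$, and let $e=(e_0,\ldots,e_m)$ be a basis of $V$ whose
convex hull avoids their kernels. Put
\[
   \omega_\ell=\bigwedge_{i=1}^m\dlog\frac{\ell_i}{\ell_0},\qquad
   H(\ell,e)=\int_{\Delta_e}\omega_\ell,
\]
where $\Delta_e\subset\mathbb P(V)$ is the image of the convex hull. The
function $H$ is holomorphic and invariant under $\operatorname{GL}(V)$. The
integral \eqref{eq:hyperlog} is $H(\ell(b),e)$ for a fixed $e$, with
$\ell_0=t_0$ and $\ell_i=t_i-a_i(b)t_0$.

For every nonempty $S\subset\{0,\ldots,m\}$, put
\[
   e_S=\sum_{i\in S}y_{S,i}\,e_i,\qquad
   \ell_S=\sum_{i\in S}y'_{S,i}\,\ell_i .
\]
The coefficients are new variables, and $X$ is the product of $B$ with their
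affine space. We work near a point where the $y_{S,i}$ are positive, the
$y'_{S,i}$ are nonzero, and each $\ell_S$ is close to one of the $\ell_i$. A
maximal chain $\pi$ of subsets gives bases $\ell^\pi=(\ell_S)_{S\in\pi}$ and
$e^\pi=(e_S)_{S\in\pi}$. We claim that
\begin{equation}\label{eq:subdivision}
   H(\ell,e)=\sum_{\pi,\rho}\pm H(\ell^\pi,e^\rho).
\end{equation}
For positive $y$, the simplices $\Delta_{e^\rho}$ form a barycentric
subdivision of $\Delta_e$. Next, the alternating sum of the forms $\omega$
obtained from $m+2$ linear forms by omitting one is zero, and $\omega$
vanishes on linearly dependent tuples. The standard chain homotopy between a
simplex and its barycentric subdivision is built face by face, so it gives
$\omega_\ell=\sum_\pi\pm\omega_{\ell^\pi}$. This proves
\eqref{eq:subdivision} for positive $y$, and hence for all nearby complex $y$.

Fix $\pi$, $\rho$ and $b$. As $(y,y')$ varies, $(\ell^\pi,e^\rho)$ runs
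submersively through the pairs of bases adapted to two complete flags, which
depend only on $b$. Near a general point $b_0$, the relative position of these
flags is constant. By the Bruhat decomposition, there is an algebraic function
$b\mapsto\gamma(b)\in\operatorname{GL}(V)$, with $\gamma(b_0)=1$, which
carries them to the flags at $b_0$. The map
$v=\gamma(b)\cdot(\ell^\pi,e^\rho)$ takes values in the variety of pairs of
bases adapted to the flags at $b_0$. It is a submersion on each fibre of
$X\to B$, and $H(\ell^\pi,e^\rho)=H(v)$. Thus \eqref{eq:subdivision} has the
required form.
\end{proof}

\begin{proposition}\label{prop:theta-addition}
Let $J=(J_1,\ldots,J_g)$ be a vector of additive functions and let $\theta$ be
a theta function. Then $e^{J_a}$, $\theta(J)$ and
$(\partial\theta/\partial z_a)(J)$ have addition theorems over every general
point.
\end{proposition}

\begin{proof}
The assertion is clear for exponentials. Write $J=\sum_jx_j$, where $x_j$ is a
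vector-valued function of $v_j$. On $X\times_BX$ there is a second such
decomposition $J=\sum_lx'_l$. Let $R$ be the field generated by the
meromorphic functions of the maps $(v_j,v'_l)$, and let $\Sigma$ be the group
generated by the $x_j$ and $x'_l$. Every element of $\Sigma$ defines an
$R$-point of the abelian variety of $\theta$.

For very general $c\in\C^g$, the germs $q(x)=\theta(c+x)$, $x\in\Sigma$, are
nonzero. By the theorem of the cube, $b(x,y)=q(x+y)/q(x)q(y)$ is
bimultiplicative modulo $R^*$. Since $b(x_j,x'_l)\in R^*$, we get
$b(J,J)\in R^*$. The map $x\mapsto q(x)^2/b(x,x)$ is a homomorphism modulo
$R^*$, and it is trivial on each $x_j$. Hence $\theta(c+J)^2\in R$. Similarly,
$x\mapsto(\partial\log\theta/\partial z_a)(c+x)$ is a homomorphism modulo $R$,
so its value at $J$ lies in $R$. The same holds with $2c$ in place of $c$.
Finally,
\[
   \theta(z)=\varphi(z)\,\theta(z+c)^2/\theta(z+2c),
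\]
where $\varphi$ is an abelian function regular at the general point of $J$. So
$\theta(J)$ and $(\partial\theta/\partial z_a)(J)$ are algebraic over $R$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We pass from $\U$ back to analytic functions by Seidenberg's embedding theorem
\cite{Seidenberg,PPR}. Let $L_0\subset L_1$ be differential fields,
differentially finitely generated over $\Q$, and suppose that $L_0$ consists
of meromorphic functions on a domain in $\C^n$. The theorem states that $L_1$
embeds over $L_0$ in the meromorphic functions on a smaller domain.

The same then holds for fields with constants $\C$ which are differentially
finitely generated over $\C$. Indeed, let $L_0\subset L_1$ be generated over
$\Q$ by the given generators. The constants of $L_1$ form a finitely generated
field, which we adjoin to $L_0$. The resulting embedding extends $\C$-linearly,
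by linear disjointness.

\begin{proof}[Proof of Theorem~\ref{thm:webs}]
More generally, let $F_1,\ldots,F_r$ be first integrals of $\F_0$ which are
algebraically dependent over the differential field in the statement. Embed in
$\U$ the differential field generated by $K$, the finitely many germs in this
dependence, and a complete system of first integrals of each $\F_j$. We are
then in the setting of Section~\ref{sec:webs}.

The $F_i\in L_0$ are algebraically dependent over $L_1\cdots L_k$. By
Lemma~\ref{lem:tame}(iv), they are dependent over $M_0$. By
Proposition~\ref{prop:commutator} and Theorem~\ref{thm:nilpotent}, applied to
$M=EM_0$, we have $M_0\subset T$. So the $F_i$ are dependent over the field
generated by finitely many elements of $\I$, admissible points and theta
elements. The equations defining these involve finitely many further elements
of the same kinds, and finitely many elements of $E$. By
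Proposition~\ref{prop:pairs}, the latter are algebraic over a single strongly
normal extension $K'$ of $K$.

Seidenberg's theorem realizes $K'$ and all these elements as meromorphic
functions, without changing $K$ or the $F_i$. By Lemma~\ref{lem:analytic}, the
$F_i$ are algebraically dependent over a theta extension of $K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=\C(X)$, with the derivations given by a transcendence basis. Let
$\F_0,\F_1,\ldots,\F_k$ be the foliations by the fibres of
$u,v_1,\ldots,v_k$. The independence of $u$ and $v_j$ means that
$N_0^*\cap N_j^*=0$. By Proposition~\ref{prop:pairs}, $E=\overline K$. The
preceding proof therefore gives a nontrivial polynomial relation among the
$F_i\circ u$ over a theta extension of $\C(X)$.

Choose a general point of its domain. There, all functions involved are
holomorphic, and some coefficient of the relation is nonzero. Restrict to an
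algebraic subvariety through this point which is \'etale over $B$. Iterated
integrals over $\C(X)$ restrict to iterated integrals over $\C(B)$ of no
greater length. We obtain a nontrivial relation among the $F_i$ over a theta
extension of $\C(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We keep the preceding notation and write $F$ for $F\circ u$. Let $\mathcal D$
be the ring of differential operators over $E=\overline K$. A first integral
of $\F_j$ is annihilated by the vector fields tangent to $\F_j$. So the
$\mathcal D$-module it generates has characteristic variety contained in
$EN_j^*$. The module $\mathcal DF$ lies in a finite sum of such modules with
$j\geq1$. Its characteristic variety is therefore contained in
$EN_0^*\cap\bigcup_{j\geq1}EN_j^*=\{0\}$, and $\dim_E\mathcal DF<\infty$.

Let $R_s$ be the set of $f\in\U$ with $\dim_E\mathcal Df<\infty$ which are
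annihilated by every product of $s+1$ operators $\sigma-1$, $\sigma\in\GG$. By
Proposition~\ref{prop:commutator}, $F\in R_{k-1}$. We show by induction that
$R_s\subset\I_s$. For $s=0$, this is Lemma~\ref{lem:tame}(iii). Let $f\in R_s$
and $W=\mathcal Df$. The products of $s$ operators $\sigma-1$ are morphisms of
differential modules $W\to E$, with common kernel $W\cap R_{s-1}$. Hence
$W/(W\cap R_{s-1})$ is a submodule of a trivial module, and it has a
horizontal basis. The lifts of this basis have differentials in
$\Omega(\I_{s-1})$, so $W\subset\I_s$.

Thus $F\in\I_{k-1}$, and we return to germs on $B$ as before. For a relation
among $p$-forms, contraction with rational multivector fields expresses each
coefficient of $u_0^*\eta_0$ as a $\C(X)$-linear combination of functions of
$u_1,\ldots,u_k$. The other indices are symmetric.
\end{proof}

\begin{remark}
Suppose that $F$ has an addition theorem and satisfies a linear differential
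equation over $\C(x)$. Its conjugates generate a Picard--Vessiot extension of
$E=\overline K$ with connected group, and they are algebraic over $M_0$. By
Proposition~\ref{prop:commutator}, the $k$-th term of the lower central series
of this group is finite, hence trivial. So the group is nilpotent. The Airy
function, with group $\operatorname{SL}_2$, therefore has no addition theorem.
Neither has the error function, with group $\Ga\rtimes\Gm$, although it is
Liouvillian.
\end{remark}

\begin{remark}\label{rmk:riccati}
The strongly normal extension in Theorem~\ref{thm:webs} cannot be omitted. Let
$\psi_1,\psi_2$ be independent solutions of $\psi''=x\psi$, and put
\[
   t(x,y)=\frac{y\psi_1(x)-\psi_1'(x)}{y\psi_2(x)-\psi_2'(x)}.
\]
For $j=1,2,3$, the function $t(x,y+j)$ is a first integral of the Riccati
foliation $y'=x-(y+j)^2$. These three functions have constant cross-ratio with
$t(x,\infty)=\psi_1/\psi_2$, which is a first integral of $\dd x=0$. The
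Galois group of the Airy equation is $\operatorname{SL}_2$, and it does not
change under algebraic extensions or strongly normal extensions with solvable
group. Hence $\psi_1/\psi_2$ is neither Liouvillian nor algebraic over a theta
extension of $\C(x,y)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abel} N.~H. Abel, \emph{M\'ethode g\'en\'erale pour trouver des
fonctions d'une seule quantit\'e variable lorsqu'une propri\'et\'e de ces
fonctions est exprim\'ee par une \'equation entre deux variables} (1823),
\OE uvres compl\`etes, vol.~I, 1--10.

\bibitem{Aomoto} K.~Aomoto, \emph{Addition theorem of Abel type for
hyper-logarithms}, Nagoya Math. J. 88 (1982), 55--71.

\bibitem{Barsotti} I.~Barsotti, \emph{Considerazioni sulle funzioni theta},
Symposia Mathematica III, Academic Press, 1970, 247--277.

\bibitem{BGSV} A.~Beilinson, A.~Goncharov, V.~Schechtman and A.~Varchenko,
\emph{Aomoto dilogarithms, mixed Hodge structures and motivic cohomology of
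pairs of triangles on the plane}, The Grothendieck Festschrift, vol.~I,
Birkh\"auser, 1990, 135--172.

\bibitem{Bonk} M.~Bonk, \emph{The addition formula for theta functions},
Aequationes Math. 53 (1997), 54--72.

\bibitem{Bottacin} F.~Bottacin, \emph{Algebraic methods in the theory of theta
functions}, Ann. Scuola Norm. Sup. Pisa (4) 17 (1990), 283--296.

\bibitem{BradenBuchstaber} H.~W. Braden and V.~M. Buchstaber, \emph{The
general analytic solution of a functional equation of addition type}, SIAM J.
Math. Anal. 28 (1997), 903--923.

\bibitem{BHMS} M.~Bridson, J.~Howie, C.~F. Miller III and H.~Short, \emph{On
the finite presentation of subdirect products and the nature of residually
free groups}, Amer. J. Math. 135 (2013), 891--933.

\bibitem{Brion} M.~Brion, \emph{The coherent cohomology ring of an algebraic
group}, Algebr. Represent. Theory 16 (2013), 1449--1467.

\bibitem{CH} Z.~Chatzidakis and E.~Hrushovski, \emph{Model theory of
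difference fields}, Trans. Amer. Math. Soc. 351 (1999), 2997--3071.

\bibitem{FW} G.~Faltings and G.~W\"ustholz, \emph{Einbettungen kommutativer
algebraischer Gruppen und einige ihrer Eigenschaften}, J. Reine Angew. Math.
354 (1984), 175--205.

\bibitem{FazoliPereira} G.~Fazoli and J.~V. Pereira, \emph{Abelian relations
are Liouvillian}, arXiv:2609.21007 (2026).

\bibitem{Kolchin} E.~R. Kolchin, \emph{Differential algebra and algebraic
groups}, Academic Press, 1973.

\bibitem{Laumon} G.~Laumon, \emph{Transformation de Fourier g\'en\'eralis\'ee},
arXiv:alg-geom/9603004 (1996).

\bibitem{MPP} D.~Mar\'in, J.~V. Pereira and L.~Pirio, \emph{On planar webs
with infinitesimal automorphisms}, Inspired by S.~S. Chern, World Scientific,
2006, 351--364.

\bibitem{McGrail} T.~McGrail, \emph{The model theory of differential fields
with finitely many commuting derivations}, J. Symbolic Logic 65 (2000),
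885--913.

\bibitem{Painleve} P.~Painlev\'e, \emph{Sur les fonctions qui admettent un
th\'eor\`eme d'addition}, Acta Math. 27 (1903), 1--54.

\bibitem{PPR} D.~Pavlov, G.~Pogudin and Yu.~Razmyslov, \emph{From algebra to
analysis: new proofs of theorems by Ritt and Seidenberg}, Proc. Amer. Math.
Soc. 150 (2022), 5085--5095.

\bibitem{PereiraPirio} J.~V. Pereira and L.~Pirio, \emph{An invitation to web
geometry}, IMPA Monographs 2, Springer, 2015.

\bibitem{Pillay} A.~Pillay, \emph{Geometric stability theory}, Oxford Logic
Guides 32, Oxford University Press, 1996.

\bibitem{Pirio} L.~Pirio, \emph{Abelian functional equations, planar web
geometry and polylogarithms}, Selecta Math. (N.S.) 11 (2005), 453--489.

\bibitem{vdPS} M.~van der Put and M.~F. Singer, \emph{Galois theory of linear
differential equations}, Springer, 2003.

\bibitem{RochbergRubel} R.~Rochberg and L.~A. Rubel, \emph{A functional
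equation}, Indiana Univ. Math. J. 41 (1992), 363--376.

\bibitem{Seidenberg} A.~Seidenberg, \emph{Abstract differential algebra and
the analytic case}, Proc. Amer. Math. Soc. 9 (1958), 159--164; II, 23 (1969),
689--691.

\bibitem{Villarino} M.~B. Villarino, \emph{Algebraic addition theorems},
arXiv:1212.6471.

\end{thebibliography}

\end{document}
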